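\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{THM}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\Hess}{\mathcal{H}ess}
\newcommand{\Grs}{G^{\mathrm{rs}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
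\newcommand{\bK}{\mathbf{K}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Canonical permutation bases for Hessenberg varieties]{Canonical permutation bases in the quantum cohomology rings of regular semisimple Hessenberg varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symmetric group $S_n$ acts on the cohomology ring of a regular semisimple Hessenberg variety by Tymoczko's dot action. The proofs of the Stanley--Stembridge conjecture imply, through a computation of characters, that some basis is permuted by this action with Young subgroups as stabilizers. We construct a canonical basis of this kind for every Hessenberg function. Namely, we prove that the big quantum cohomology ring is semisimple at the generic $S_n$-invariant parameter, and that the dot action permutes its primitive idempotents with Young stabilizers. It follows that the ordinary cohomology ring, with its dot action, is a flat limit of rings of functions on a finite $S_n$-set, and that every sum of its Young permutation summands is afforded by a graded quotient ring. The basis lifts to completed $T$-equivariant cohomology. The proof uses the decomposition theorems of Iritani and Iritani--Koto to turn the spectrum of quantum cohomology into a trace on the group algebra of $S_n$.
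\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $h:[n]\to[n]$ be a nondecreasing function with $h(i)\ge i$, and let $\sS$ be an $n\times n$ matrix with distinct eigenvalues. The regular semisimple Hessenberg variety $\Hess(\sS,h)$ consists of the complete flags $F$ in $\C^n$ with $\sS F_i\subseteq F_{h(i)}$ for all $i$. Tymoczko \cite{Tym} defined an action of $S_n$ on the ring $H^*(\Hess(\sS,h))$, called the dot action. As conjectured by Shareshian and Wachs \cite{SW} and proved by Brosnan--Chow \cite{BC} and Guay-Paquet \cite{GP}, its character is that of $\sum_\lambda c_\lambda(h)M^\lambda$. Here $M^\lambda=\C[S_n/S_\lambda]$ is a Young permutation module, and $c_\lambda(h)$ is the coefficient of $e_\lambda$ in the chromatic symmetric function of the unit interval graph of $h$. The Stanley--Stembridge conjecture \cite{SS,Sta} amounts to the inequalities $c_\lambda(h)\ge0$.

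Harada, Precup, and Tymoczko \cite{HPT} formulated a program for explaining these inequalities: construct a basis that the dot action permutes, with Young subgroups as stabilizers. Such bases have been built for special $h$ by Abe--Horiguchi--Masuda \cite{AHM}, Cho--Hong--Lee \cite{CHL}, and Cho--Park \cite{CP}, and parts of bases are constructed in \cite{HPT}. Meanwhile Hikita \cite{Hik} proved the inequalities (see also \cite{GMRWW}), and their graded refinement was proved in \cite{OAI}. A permutation basis therefore always exists. But these theorems are statements about characters. They do not single out a basis, and they do not relate the permutation structure to the cup product.

We obtain both from one source. A group of automorphisms of a semisimple commutative algebra has an evident permutation basis, the primitive idempotents. A cohomology ring is far from semisimple, but it has a natural deformation, the big quantum product $\star$. The dot action is a monodromy action, so it preserves $\star$ as long as the deformation parameters are $S_n$-invariant. We take these parameters to be generic and work over an algebraically closed field $K$ containing them; see Section~\ref{sec:quantum}.

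\begin{THM}[Theorem~\ref{thm:main}]\label{THM1}
For every Hessenberg function $h$, the algebra $(H^*(\Hess(\sS,h))\otimes K,\star)$ is isomorphic to $K^{n!}$. Its primitive idempotents form a basis that is permuted by the dot action. As an $S_n$-set, this basis is isomorphic to
\[
\Sigma_h:=\bigsqcup_{\lambda\vdash n}\,(S_n/S_\lambda)^{\sqcup c_\lambda(h)} .
\]
\end{THM}

The basis involves no choices, and $c_\lambda(h)$ becomes the number of orbits of type $\lambda$ on a finite set attached to the variety. Semisimplicity along the invariant parameters is stronger than generic semisimplicity. For instance, the quantum cohomology of a cubic surface is generically semisimple \cite{Bay}. It cannot be semisimple at a monodromy-invariant parameter, because $W(E_6)$ acts faithfully on the $9$-dimensional cohomology and does not embed in $S_9$.

Theorem~\ref{THM1} has consequences for the ordinary cohomology ring, for which no presentation is known in general.

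\begin{THM}[Theorem~\ref{thm:classical}]\label{THM2}
Let $H=H^*(\Hess(\sS,h);\C)$.
\begin{enumerate}
\item The ring $H$ has an $S_n$-equivariant flat deformation whose general fiber is the ring of functions on $\Sigma_h$.
\item For any integers $0\le d_\lambda\le c_\lambda(h)$ there is a homogeneous $S_n$-stable ideal $I\subseteq H$ with $H/I\cong\bigoplus_\lambda (M^\lambda)^{\oplus d_\lambda}$.
\end{enumerate}
\end{THM}

The program of \cite{HPT} is set in equivariant cohomology for the diagonal torus $T$. Our basis lifts to that setting after completion.

\begin{THM}[Theorem~\ref{thm:equivariant}]\label{THM3}
The basis of Theorem~\ref{THM1} lifts to a basis of the $K[[t_1,\dots,t_n]]$-module $H^*_T(\Hess(\sS,h))\otimes_{\C[t]}K[[t]]$ that consists of idempotents for the equivariant quantum product and is permuted by the dot action with the same stabilizers.
\end{THM}

Here is the method. To a smooth projective family over the regular semisimple matrices we attach the monodromy set of reduced points of the spectrum of quantum cohomology, together with the length of the nonreduced part. The theorems of Iritani \cite{Ir} and Iritani--Koto \cite{IK} make this invariant additive for blowups and projective bundles. We evaluate it on Bott--Samelson versions of Hessenberg varieties and show that the values define a trace on $\Q[S_n]$. A trace is determined by its values on the sums over Young subgroups, and there the variety is a flag bundle over the finite set $S_n/S_\lambda$.

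The idea of extracting an additive invariant from quantum cohomology along an invariant locus comes from the theory of atoms of Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY}; see also \cite{CKK}. They use it to obstruct rationality. Blowups and projective bundles were used to compute the dot action by Kiem and Lee \cite{KL} and by Horiguchi, Masuda, and Sato \cite{HMS}. The link between varieties of this kind and traces goes back to Lusztig's character sheaves and is developed by Abreu and Nigro \cite{AN}. We do not assume that $c_\lambda(h)\ge0$, so the argument also proves these inequalities, and more generally those of Stembridge for products of interval symmetrizers (Remark~\ref{rem:stembridge}).

Our results leave part of the program open. The idempotents are not homogeneous, and we do not have closed formulas for them like those for the classes in \cite{HPT}. The method also needs smoothness, so it does not reach Haiman's conjecture \cite{Hai} for singular Schubert varieties, whose hook case is proved in \cite{McN}.

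Section~\ref{sec:background} collects background and states the decomposition theorem that we use. Section~\ref{sec:invariant} constructs the additive invariant, and Section~\ref{sec:BS} computes it for Bott--Samelson families. Section~\ref{sec:main} proves the three theorems and ends with an example and an open problem.

\section{Background}\label{sec:background}

Cohomology has complex coefficients unless we say otherwise. Varieties are of pure dimension but need not be connected.

\subsection{Hessenberg varieties and the dot action}

Let $G=GL_n(\C)$, let $\Fl$ be the variety of complete flags in $\C^n$, and let $\Grs\subset G$ be the set of matrices with distinct eigenvalues. Adding a scalar to $\sS$ does not change $\Hess(\sS,h)$, so after conjugation we may assume that $\sS\in\Grs$ is diagonal. Put $\Pi=\pi_1(\Grs,\sS)$. Monodromy of the eigenlines gives a surjection $\Pi\to S_n$.

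The varieties $\Hess(g,h)$ for $g\in\Grs$ form a smooth projective family $\cY_h\to\Grs$. Brosnan and Chow \cite{BC} proved that the monodromy action of $\Pi$ on $H^*(\Hess(\sS,h))$ factors through $S_n$ and is the dot action.

The equivariant cohomology $H^*_T(\Hess(\sS,h))$ is free over $\C[t]=\C[t_1,\dots,t_n]$, and a class $f$ is determined by its restrictions $f(w)\in\C[t]$ to the permutation flags. The dot action is $(v\cdot f)(w)=v(f(v^{-1}w))$. Setting $t=0$ recovers ordinary cohomology with its dot action \cite{Tym}.

\subsection{Traces on the group algebra}

For an interval $J\subseteq[n]$, let $S_J$ be the group of permutations of $J$, and put $C_J=\sum_{w\in S_J}w\in\Q[S_n]$. We write $C_i=C_{\{i,i+1\}}=1+s_i$. For a partition $\mu$ of $n$, put $C_\mu=\sum_{w\in S_\mu}w$. The \textbf{monomial characters} $\phi^\lambda$ form the basis of class functions dual to the characters of the $M^\mu$. We extend them linearly to $\Q[S_n]$. By \cite[Section~5]{Sta},
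\begin{equation}\label{eq:c}
c_\lambda(h)=\phi^\lambda(C_h),\qquad\text{where}\quad C_h=\sum_{w:\ w(i)\le h(i)\text{ for all }i}w .
\end{equation}

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item The algebra $\Q[S_n]$ is generated by $C_1,\dots,C_{n-1}$, with defining relations
\[
C_i^2=2C_i,\qquad C_iC_j=C_jC_i\ \ (|i-j|\ge2),\qquad C_iC_{i+1}C_i-C_i=C_{i+1}C_iC_{i+1}-C_{i+1}.
\]
\item Let $J$ be an interval of size $m\ge3$. Let $J'$ be $J$ with one endpoint removed, and let $J''\subset J$ be the two-element interval containing that endpoint. Then
\[
C_{J'}C_{J''}C_{J'}=(m-2)!\,\bigl(C_J+(m-2)C_{J'}\bigr).
\]
\item Let $\beta$ be a linear map from $\Q[S_n]$ to a $\Q$-vector space with $\beta(ab)=\beta(ba)$ for all $a,b$. Then
\[
\beta(a)=\sum_{\lambda\vdash n}\phi^\lambda(a)\,\frac{\beta(C_\lambda)}{|S_\lambda|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Substituting $C_i=1+s_i$ in (1) gives the Coxeter relations. For (2), write $C_{J''}=1+s$. We have $C_{J'}^2=(m-1)!\,C_{J'}$. Also $S_{J'}sS_{J'}=S_J\setminus S_{J'}$, so counting terms gives $C_{J'}sC_{J'}=(m-2)!\,(C_J-C_{J'})$. Adding the two identities proves (2). In (3), $\beta$ is a vector-valued class function, so $\beta=\sum_\lambda\phi^\lambda v_\lambda$ for some vectors $v_\lambda$. Frobenius reciprocity gives $\phi^\lambda(C_\mu)=|S_\mu|\,\delta_{\lambda\mu}$, which determines the $v_\lambda$.
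\end{proof}

\subsection{Quantum cohomology at invariant parameters}\label{sec:quantum}

We refer to \cite{Man} for Gromov--Witten invariants and their standard properties. Let $Y$ be a smooth projective variety without odd cohomology, with Poincar\'e pairing $(\ ,\ )$. Write a class as $\sigma=\sigma^{(0)}+\sigma^{(2)}+\sigma'$, where the three terms have degrees $0$, $2$, and at least $4$. Given multiplicative weights $\mathrm{wt}(d)$ for the effective classes $d\in H_2(Y;\Z)$, the \textbf{big quantum product} at $\sigma$ is defined by
\begin{equation}\label{eq:product}
(a\star_\sigma b,\,c)=\sum_{d}\sum_{k\ge0}\frac{\mathrm{wt}(d)\,e^{\sigma^{(2)}\cdot d}}{k!}\,\langle a,b,c,\underbrace{\sigma',\dots,\sigma'}_{k}\rangle_{0,k+3,d}.
\end{equation}
For fixed $d$, the dimension axiom leaves only finitely many $k$. The product is commutative and associative, with unit $1$.

By a \textbf{family} we mean a smooth projective morphism $\cY\to\Grs$ whose fiber $Y$ over $\sS$ has no odd cohomology. The group $\Pi$ acts on $H^*(Y)$ and $H_2(Y;\Z)$. It preserves the Poincar\'e pairing, the classes of vector bundles on $\cY$, and, by deformation invariance, the Gromov--Witten invariants. In particular there is a $\Pi$-invariant ample class $\omega$.

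For $d\in H_2(Y;\Z)$, let $\bar d$ be the linear form that $d$ defines on $H^2(Y)^\Pi$. Let $E_Y$ be the monoid of forms $\bar d$ with $d$ effective or zero. Only finitely many effective classes have $\omega\cdot d$ below a given bound. Hence the formal sums
\[
\sum_{\delta\in E_Y}P_\delta(\tau')\,y^\delta,\qquad P_\delta\text{ a polynomial function of }\tau'\in H^{\ge4}(Y)^\Pi,
\]
form a ring $\Lambda_Y$. Comparing terms with the least value of $\delta(\omega)$ shows that $\Lambda_Y$ is a domain. Let $K_Y$ be an algebraic closure of its fraction field.

\begin{definition}
The product $\star$ on $H^*(Y)\otimes\Lambda_Y$ is \eqref{eq:product} with $\mathrm{wt}(d)=y^{\bar d}$ and $\sigma=\tau'$. We put $A(\cY)=(H^*(Y)\otimes K_Y,\star)$, and we let $U_Y\subseteq\Lambda_Y$ be the $\C$-subalgebra generated by the structure constants of $\star$.
\end{definition}

Each $\gamma\in\Pi$ fixes $\tau'$ and satisfies $\overline{\gamma d}=\bar d$. So $\Pi$ acts on $A(\cY)$ by $K_Y$-algebra automorphisms. The constant term map $\Lambda_Y\to\C$ specializes $\star$ to the cup product. Give $y^\delta$ degree $\delta(c_1(Y))$, and give linear coordinates on $H^{2k}(Y)^\Pi$ degree $1-k$. Then the structure constants in a homogeneous basis are homogeneous series, so every element of $U_Y$ is a finite sum of homogeneous series.

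\subsection{Blowups and projective bundles}

Let $X$ be a smooth projective variety, and let $\pi:\widehat X\to X$ be one of the following.
\begin{enumerate}
\item[(A)] The blowup along a smooth closed subvariety $Z$ of codimension $r\ge2$, with normal bundle $N$. Put $(Y_1,\dots,Y_r)=(X,Z,\dots,Z)$, $\kappa_1=0$, and $\kappa_j=c_1(N)/(r-1)$ for $j\ge2$.
\item[(B)] The bundle of lines in a vector bundle $V$ of rank $r\ge2$ whose dual is globally generated. Put $Y_j=X$ and $\kappa_j=c_1(V)/r$ for $1\le j\le r$.
\end{enumerate}
Assume that the $Y_j$ have no odd cohomology. Let $\iota_j:Y_j\to X$ be the inclusion, and let $p=c_1(\mathcal O(1))\in H^2(\widehat X)$. In case (A), $p$ is minus the exceptional divisor. Let $\kk=\C((q^{-1/\ell}))$ for a sufficiently divisible $\ell$, and let $\kk[[Q]]$ be the Novikov ring of $X$ over $\kk$. We use the weights
\begin{equation}\label{eq:weights}
\mathrm{wt}(d)=Q^{\pi_*d}\,q^{\,p\cdot d}\ \text{ on }\widehat X,\qquad \mathrm{wt}(d)=Q^{\iota_{j*}d}\,q^{-\kappa_j\cdot d}\ \text{ on }Y_j .
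\end{equation}

\begin{theorem}[{Iritani \cite[Theorems 1.1 and 5.18]{Ir}; Iritani--Koto \cite[Theorems 1.7 and 5.1]{IK}}]\label{thm:iritani}
There are formal series $\sigma_j\in H^*(Y_j)\otimes\kk[[Q]][[\tau]]$ in $\tau\in H^*(\widehat X)$ with the following properties.
\begin{enumerate}
\item Let $\sigma_j^\circ$ be the value of $\sigma_j$ at $Q=\tau=0$. Its component of degree $2$ lies in $H^2(Y_j;\C)$, so \eqref{eq:product} is defined at $\sigma_j$.
\item The differential of $\sigma=(\sigma_1,\dots,\sigma_r)$ with respect to $\tau$ is an isomorphism of $\kk[[Q]][[\tau]]$-algebras
\[
\bigl(H^*(\widehat X),\star_\tau\bigr)\ \xrightarrow{\ \sim\ }\ \prod_{j=1}^r\bigl(H^*(Y_j),\star_{\sigma_j}\bigr).
\]
\item The series $\sigma$ is given by a universal procedure in terms of the cohomology rings, the maps between them, the Chern classes, and the genus zero Gromov--Witten invariants of the $Y_j$. Thus it commutes with every automorphism of these data.
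\end{enumerate}
\end{theorem}

\begin{remark}
The cited theorems give isomorphisms of quantum $D$-modules, and (2) is their consequence at $z=0$. Part (3) is the reconstruction algorithm in Section~5 of each paper: the initial values are explicit expressions in the classical data, and $\sigma$ is then obtained by a Birkhoff factorization. If $X$ is disconnected, the theorem applies to each component. We also allow $Z$ to be disconnected, with one variable $q$ for the whole exceptional divisor. The proof in \cite{Ir} is the same in that case, since it treats the $\C^*$-fixed components of the blowup of $X\times\PP^1$ along $Z\times\{0\}$ one at a time. This is the form in which the theorem is used for equivariant blowups in \cite{CKK}.
\end{remark}

\section{An additive invariant of families}\label{sec:invariant}

Let $\cB$ be the $\Q$-vector space whose basis consists of the isomorphism classes of finite transitive $\Pi$-sets and one further symbol $\mathbf n$. A finite $\Pi$-set $\Sigma$ has a class $[\Sigma]\in\cB$, the sum of its orbits, and this class determines $\Sigma$ up to isomorphism.

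Let $A$ be a finite-dimensional commutative algebra over an algebraically closed field, on which $\Pi$ acts by algebra automorphisms. Then $A$ is a product of local algebras, and $\Pi$ permutes the factors. Let $\Sigma(A)$ be the $\Pi$-set of factors of dimension $1$, and let $\nu(A)$ be the sum of the dimensions of the other factors. Put
\[
[A]=[\Sigma(A)]+\nu(A)\,\mathbf n\in\cB .
\]
We have $[A\times A']=[A]+[A']$, and $A$ is semisimple exactly when $\nu(A)=0$. The class $[A]$ does not change when scalars are extended to a larger algebraically closed field. For a family $\cY$ we define
\[
[\cY]=[A(\cY)] .
\]

To compare different families we need to compute this class over other coefficient rings.

\begin{lemma}\label{lem:basechange}
Let $\rho:U_Y\to R$ be an injective homomorphism of $\C$-algebras with $R$ a domain, and let $L$ be an algebraic closure of the fraction field of $R$. Give $H^*(Y)\otimes L$ the product obtained from $\star$ through $\rho$. Then its class is $[\cY]$.
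\end{lemma}

\begin{proof}
This algebra and $A(\cY)$ are both obtained by extension of scalars from one algebra over an algebraic closure of the fraction field of $U_Y$.
\end{proof}

Injectivity will come from the linear independence of exponentials. If $\delta_1,\dots,\delta_m$ are distinct linear forms in variables $x$, and $P_1,\dots,P_m$ are polynomials in other variables $x'$ over a field containing $\C$, then
\begin{equation}\label{eq:exp}
\sum_i e^{\delta_i(x)}P_i(x')=0\quad\Longrightarrow\quad P_1=\dots=P_m=0 .
\end{equation}

\begin{proposition}\label{prop:additive}
Let $\cX$ be a family.
\begin{enumerate}
\item If $\cZ\subset\cX$ is a closed subfamily of codimension $r\ge2$, then $[\mathrm{Bl}_{\cZ}\cX]=[\cX]+(r-1)[\cZ]$.
\item If $\mathcal V$ is a vector bundle of rank $r\ge1$ on $\cX$, then $[\PP(\mathcal V)]=r[\cX]$. The bundle of complete flags in $\mathcal V$ has class $r!\,[\cX]$.
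\end{enumerate}
\end{proposition}

\begin{proof}
A flag bundle is a tower of projective bundles, so it suffices to treat the blowup and $\PP(\mathcal V)$ with $r\ge2$. Fix a relatively ample line bundle on $\cX$, with class $\omega\in H^2(X;\Z)^\Pi$. After twisting $\mathcal V$ by a negative power of it, the fiber over $\sS$ is as in case (A) or (B) of Theorem~\ref{thm:iritani}.

\smallskip
\noindent\textbf{Step 1: an equivariant isomorphism.}
All the data in Theorem~\ref{thm:iritani}(3) are preserved by monodromy. So each $\gamma\in\Pi$ commutes with $\sigma$, where $\gamma$ fixes $q$ and sends $Q^e$ to $Q^{\gamma e}$. (The exponents $e$ that occur in $\sigma$ are sums of images of classes with nonzero Gromov--Witten invariants, and these sums form a $\Pi$-stable set.) Now substitute $Q^e\mapsto Q^{\omega\cdot e}$, so that $Q$ becomes a single variable fixed by $\Pi$. Then $\sigma(\gamma\tau)=\gamma\sigma(\tau)$.

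Restrict $\tau$ to $H^*(\widehat X)^\Pi$, and let $R$ be the ring of power series over $\kk$ in $Q$ and the coordinates of $\tau$. Each $\sigma_j$ now lies in $H^*(Y_j)^\Pi\otimes R$, and the differential of $\sigma$ at $\tau$ commutes with $\Pi$. We obtain a $\Pi$-equivariant isomorphism of $R$-algebras
\begin{equation}\label{eq:iso}
\bigl(H^*(\widehat X)\otimes R,\star_\tau\bigr)\cong\prod_{j=1}^r\bigl(H^*(Y_j)\otimes R,\star_{\sigma_j}\bigr).
\end{equation}
By Lemma~\ref{lem:basechange}, it remains to show that each product in \eqref{eq:iso} comes from $\star$ through an injective map to $R$.

\smallskip
\noindent\textbf{Step 2: the factors on the right.}
At $Q=\tau=0$, the differential of $\sigma$ is an equivariant linear isomorphism over $\kk$. It therefore restricts to an isomorphism on $\Pi$-invariants. Put $u_j=\sigma_j-\sigma_j^\circ$. By the formal inverse function theorem, $R$ is the ring of power series over $\kk$ in $Q$ and the coordinates of the classes $u_j\in H^*(Y_j)^\Pi$.

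By \eqref{eq:product} and \eqref{eq:weights}, the product $\star_{\sigma_j}$ comes from the homomorphism $\Lambda_{Y_j}\to R$ given by
\[
\sum_\delta P_\delta\,y^\delta\ \longmapsto\ \sum_\delta Q^{\delta(\iota_j^*\omega)}\,b_\delta\,e^{\delta(u_j^{(2)})}\,P_\delta\bigl((\sigma_j^{\circ})'+u_j'\bigr),
\qquad b_\delta=q^{-\delta(\kappa_j)}e^{\delta((\sigma_j^{\circ})^{(2)})}\in\kk^\times .
\]
Since $\iota_j^*\omega$ is ample, only finitely many $\delta$ contribute to each power of $Q$. They are distinct linear forms on $H^2(Y_j)^\Pi$. If the image is zero, then \eqref{eq:exp} shows that every $P_\delta$ is zero.

\smallskip
\noindent\textbf{Step 3: the left side.}
The product $\star_\tau$ comes from the substitution
\[
\sum_\delta P_\delta\,y^\delta\ \longmapsto\ \sum_\delta Q^{\delta(\pi^*\omega)}\,q^{\delta(p)}\,e^{\delta(\tau^{(2)})}\,P_\delta(\tau').
\]
The class $k\pi^*\omega+p$ is ample for large $k$, so only finitely many $\delta$ contribute to each monomial $Q^aq^b$. Moreover, $c_1(\widehat X)$ is the sum of a class pulled back from $X$ and a positive multiple of $p$, namely $(r-1)p$ in case (A) and $rp$ in case (B). Fixing $a$ leaves finitely many classes $\pi_*d$. So for a homogeneous series, fixing $a$ and a monomial in $\tau'$ leaves finitely many values of $b$. The substitution therefore defines a ring homomorphism $U_{\widehat X}\to\C[q^{\pm1}][[Q,\tau]]\subset R$. Applying \eqref{eq:exp} to the coefficient of each $Q^aq^b$ shows that it is injective.
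\end{proof}

\section{The invariant of a Bott--Samelson family}\label{sec:BS}

We first describe a source of families. Let $W$ be a smooth closed $G$-stable subvariety of a product of partial flag varieties, with an equivariant map $(f_0,f_1):W\to\Fl\times\Fl$. Put
\[
\cY(W)=\{(g,z)\in\Grs\times W\mid f_1(z)=g\,f_0(z)\}.
\]

\begin{lemma}\label{lem:family}
The map $\cY(W)\to\Grs$ is a family. The construction takes blowups along smooth $G$-stable centers to blowups along subfamilies of the same codimension, and it takes flag bundles of equivariant vector bundles to flag bundles.
\end{lemma}

\begin{proof}
The map $G\times\Fl\to\Fl\times\Fl$ given by $(g,F)\mapsto(F,gF)$ is smooth. Hence $\cY(W)\to W$ is smooth, and $\cY(W)$ is smooth of dimension $\dim W+\dim G-\dim\Fl$. Blowups and flag bundles commute with smooth base change.

The fiber over $g\in\Grs$ is the preimage in $W$ of the graph of $g$. We claim that this graph is transverse to every $G$-orbit in $\Fl\times\Fl$. Under the trace form, a covector at $(F,gF)$ that annihilates the orbit has the form $(x,-x)$ with $x$ nilpotent. Tangent vectors to the graph are represented by pairs $(\xi,g\xi g^{-1})$ with $\xi\in\mathfrak{gl}_n$. If the covector annihilates these too, then $x$ commutes with $g$. So $x$ is semisimple, and $x=0$. This proves the claim.

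By equivariance, $W\to\Fl\times\Fl$ is transverse to the graph. Thus the fibers of the projective map $\cY(W)\to\Grs$ are smooth of dimension $\dim W-\dim\Fl$, and the map is smooth. Finally, $T$ acts on the fiber over $\sS$ with finitely many fixed points, so that fiber has no odd cohomology.
\end{proof}

For an interval $J\subseteq[n]$, write $F\sim_JF'$ if $F_i=F'_i$ for every $i$ with $\{i,i+1\}\not\subseteq J$. For a word $\bJ=(J_1,\dots,J_k)$ of intervals, with $k\ge0$, let
\[
W_{\bJ}=\{(F^0,\dots,F^k)\in\Fl^{k+1}\mid F^{j-1}\sim_{J_j}F^j\text{ for }1\le j\le k\},\qquad (f_0,f_1)=(F^0,F^k).
\]
This is a tower of flag bundles over $\Fl$. We call $\cY_{\bJ}=\cY(W_{\bJ})$ the \textbf{Bott--Samelson family} of $\bJ$, and we abbreviate $[\cY_{\bJ}]$ to $[\bJ]$. In a word, the letter $i$ stands for the interval $\{i,i+1\}$. Intervals of size $1$ can be deleted without changing the family.

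\begin{proposition}\label{prop:relations}
Let $\bI$ and $\bK$ be any words.
\begin{enumerate}
\item $[\bI,i,i,\bK]=2[\bI,i,\bK]$, and $[\bI,i,j,\bK]=[\bI,j,i,\bK]$ if $|i-j|\ge2$.
\item For $J,J',J''$ and $m$ as in Lemma~\ref{lem:algebra}(2),
\[
[\bI,J',J'',J',\bK]=(m-2)!\,\bigl([\bI,J,\bK]+(m-2)[\bI,J',\bK]\bigr).
\]
\item $[\bI,\bK]=[\bK,\bI]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Forgetting the flag between the two letters $i$ gives a $\PP^1$-bundle, namely $\PP(F_{i+1}/F_{i-1})$ for either neighboring flag $F$. Now apply Proposition~\ref{prop:additive}(2). If $|i-j|\ge2$, the flag between the letters $i$ and $j$ is determined by its two neighbors. Both orders impose the condition that the neighbors agree outside dimensions $i$ and $j$, so the families are isomorphic.

(2) Let $J=[a,b]$, and suppose first that $J'=[a,b-1]$. On $W=W_{\bI,J,\bK}$, let $F$ and $F'$ be the flags on the two sides of the letter $J$. They induce complete flags in the rank $m$ bundle $V=F_b/F_{a-1}$. Let $P,P'\subset V$ be the hyperplanes in these flags. The composite $P\to V\to V/P'$ is a section $s$ of the bundle $P^*\otimes(V/P')$ of rank $m-1$. It vanishes exactly where $P=P'$, which is the subvariety $W_{\bI,J',\bK}$. It vanishes transversally, because for fixed $F$ the hyperplane $P'$ varies freely. The blowup of $W$ along this subvariety is therefore the variety of lines in $P^*\otimes(V/P')$ that contain $s$. Equivalently, it is
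\[
\widetilde W=\{(z,L)\mid z\in W,\ L\subseteq P\cap P',\ \dim L=m-2\}.
\]

A chain $F\sim_{J'}F^{(1)}\sim_{J''}F^{(2)}\sim_{J'}F'$ amounts to two flags in $V$ that agree up to dimension $m-2$ and have hyperplanes $P$ and $P'$. So $W_{\bI,J',J'',J',\bK}$ is the bundle of complete flags in $L$ over $\widetilde W$. The formula follows from Lemma~\ref{lem:family} and Proposition~\ref{prop:additive}. If $J'=[a+1,b]$, the same argument applies to the dual flags in $V^*$.

(3) The map $(g,F^0,\dots,F^k)\mapsto(g,F^1,\dots,F^k,gF^1)$ is an isomorphism over $\Grs$ from $\cY_{J_1,\dots,J_k}$ to $\cY_{J_2,\dots,J_k,J_1}$.
\end{proof}

We regard $S_n$-sets as $\Pi$-sets through the surjection $\Pi\to S_n$.

\begin{theorem}\label{thm:BS}
For every word $\bJ=(J_1,\dots,J_k)$,
\[
[\bJ]=\sum_{\lambda\vdash n}\phi^\lambda(C_{J_1}\cdots C_{J_k})\,[S_n/S_\lambda].
\]
In particular $A(\cY_{\bJ})$ is semisimple, and $\Pi$ permutes its primitive idempotents through $S_n$, with stabilizers conjugate to Young subgroups.
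\end{theorem}

\begin{proof}
Define a linear map from the free $\Q$-algebra on the letters $1,\dots,n-1$ to $\cB$ by sending each word to its class. Proposition~\ref{prop:relations}(2) with $m=3$, applied at both endpoints, gives
\[
[\bI,i,i+1,i,\bK]-[\bI,i,\bK]=[\bI,i+1,i,i+1,\bK]-[\bI,i+1,\bK].
\]
Together with Proposition~\ref{prop:relations}(1), this shows that the map kills the two-sided ideal generated by the relations in Lemma~\ref{lem:algebra}(1). It therefore descends to a linear map $\beta:\Q[S_n]\to\cB$. By Proposition~\ref{prop:relations}(3), $\beta(ab)=\beta(ba)$.

We claim that $[\bJ]=\beta(C_{J_1}\cdots C_{J_k})$ for every word of intervals, and we argue by induction on $\sum_j4^{|J_j|}$. The claim holds by definition when all the intervals have size at most $2$. Otherwise write $\bJ=(\bI,J,\bK)$ with $|J|\ge3$. The induction hypothesis applies to $(\bI,J',J'',J',\bK)$ and to $(\bI,J',\bK)$. Comparing Proposition~\ref{prop:relations}(2) with Lemma~\ref{lem:algebra}(2) then gives the claim for $\bJ$.

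Now let $\lambda\vdash n$, and let $\bJ$ consist of the consecutive disjoint intervals of sizes $\lambda_1,\lambda_2,\dots$, so that the product of the $C_{J_j}$ is $C_\lambda$. A point of $\cY_{\bJ}$ is determined by $g$ and $F^0$. The only condition is that the subspaces of $F^0$ of dimensions $\lambda_1,\lambda_1+\lambda_2,\dots$ are $g$-stable. The $g$-stable partial flags of this type correspond to ordered set partitions of the eigenlines. They form a finite \'etale cover of $\Grs$ with fiber $S_n/S_\lambda$. The quantum cohomology of a finite set is its ring of functions, so this cover has class $[S_n/S_\lambda]$. The family $\cY_{\bJ}$ is a tower over it of flag bundles of ranks $\lambda_1,\lambda_2,\dots$. By Proposition~\ref{prop:additive}(2),
\[
\beta(C_\lambda)=|S_\lambda|\,[S_n/S_\lambda].
\]
Lemma~\ref{lem:algebra}(3) now gives the formula. The symbol $\mathbf n$ does not occur in it, and neither does any transitive $\Pi$-set other than the $S_n/S_\lambda$. This proves the last assertion.
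\end{proof}

\begin{remark}\label{rem:stembridge}
The sets $S_n/S_\lambda$ are pairwise nonisomorphic, so $\phi^\lambda(C_{J_1}\cdots C_{J_k})$ is a number of orbits. Its nonnegativity was conjectured by Stembridge \cite[Conjecture~5.2]{Ste}; see \cite{MN,Pyl} for recent work on that conjecture.
\end{remark}

\section{Permutation bases for Hessenberg varieties}\label{sec:main}

Throughout this section $Y=\Hess(\sS,h)$, $H=H^*(Y)$, and $K=K_Y$. Recall that $\Pi$ acts on $H$ by the dot action.

\begin{theorem}\label{thm:main}
The algebra $A(\cY_h)=(H\otimes K,\star)$ is isomorphic to $K^{n!}$, and its $S_n$-set of primitive idempotents is isomorphic to $\Sigma_h$.
\end{theorem}

\begin{proof}
Let $\bJ=(J_1,\dots,J_n)$ with $J_i=[i,h(i)]$, and put $D=\prod_i(h(i)-i)!$. Consider a chain $F=F^0,F^1,\dots,F^n=F'$ in $W_{\bJ}$. Step $i$ changes only subspaces of dimensions $i,\dots,h(i)-1$. Since $h$ is nondecreasing, it follows that
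\begin{equation}\label{eq:chain}
F^i_k=F'_k\ \text{ for }k\le i,\qquad F^i_k=F_k\ \text{ for }k\ge h(i).
\end{equation}
In particular $F'_i\subseteq F_{h(i)}$ for all $i$. Conversely, if $F$ and $F'$ satisfy these inclusions, then any flags $F^i$ satisfying \eqref{eq:chain} form a chain in $W_{\bJ}$. Choosing $F^i$ means choosing a complete flag in $F_{h(i)}/F'_i$.

Taking $F'=gF$, we see that $\cY_{\bJ}$ is the fiber product over $\cY_h$ of the flag bundles of the vector bundles $F_{h(i)}/gF_i$. So $[\bJ]=D\,[\cY_h]$ by Proposition~\ref{prop:additive}(2). Counting instead the chains of permutation flags that start at the standard flag gives $C_{J_1}\cdots C_{J_n}=D\,C_h$. By Theorem~\ref{thm:BS} and \eqref{eq:c},
\[
[\cY_h]=\sum_{\lambda\vdash n}c_\lambda(h)\,[S_n/S_\lambda].
\]
Thus $\nu(A(\cY_h))=0$ and $\Sigma(A(\cY_h))\cong\Sigma_h$. Finally $\dim H=n!$, the number of $T$-fixed points of $Y$.
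\end{proof}

The basis is orthogonal for the Poincar\'e pairing, since distinct primitive idempotents satisfy $(e,e')=(e\star e',1)=0$. We next return to complex coefficients and the cup product.

\begin{theorem}\label{thm:classical}
\begin{enumerate}
\item There are an irreducible affine variety $B$, a point $0\in B$, and an algebraic family $(\star_b)_{b\in B}$ of $S_n$-invariant commutative algebra structures on $H$ with the following properties. The product $\star_0$ is the cup product. For $b$ in a dense open subset of $B$, the algebra $(H,\star_b)$ is $S_n$-equivariantly isomorphic to the algebra of functions on $\Sigma_h$.
\item For any integers $0\le d_\lambda\le c_\lambda(h)$, the cohomology ring $H$ has a homogeneous $S_n$-stable ideal $I$ with $H/I\cong\bigoplus_\lambda(M^\lambda)^{\oplus d_\lambda}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The ring $U_Y$ is a finitely generated domain over $\C$. Let $B=\Spec U_Y$, and let $0$ be the point given by the constant term map. The algebra $\mathcal A=(H\otimes U_Y,\star)$ is free over $U_Y$, and its fiber at $0$ is the cohomology ring. By Theorem~\ref{thm:main}, the discriminant of its trace form is a nonzero element of $U_Y$. Let $B^\circ$ be the open set on which it does not vanish.

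The map $\Spec\mathcal A\to B$ is finite \'etale over $B^\circ$. The fixed locus of each subgroup of $S_n$ is open and closed in this cover, so it has constant degree over the connected variety $B^\circ$. A finite $S_n$-set is determined by the numbers of fixed points of all subgroups. Hence every fiber over $B^\circ$ is isomorphic to the geometric generic fiber, which is $\Sigma_h$.

(2) The set $B^\circ$ is dense in $B$ in the Euclidean topology, so we may choose points $b_k\in B^\circ$ tending to $0$. Choose an $S_n$-stable subset of $\Sigma_h$ with $d_\lambda$ orbits of type $\lambda$ for each $\lambda$. Let $I_k\subseteq(H,\star_{b_k})$ be the ideal of functions that vanish on it. A subsequence of the $I_k$ converges in a Grassmannian of $H$ to a subspace $I_\infty$. By continuity, $I_\infty$ is an $S_n$-stable ideal for the cup product, with the same character as the $I_k$. Let $I$ be the span of the lowest-degree components of the elements of $I_\infty$. This is a homogeneous $S_n$-stable ideal. It is the associated graded module of $I_\infty$, so it has the same character too.
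\end{proof}

For the equivariant statement, choose a degree-preserving linear section of the surjection $H^*_T(Y)^{S_n}\to H^{S_n}$, and use it to lift $\tau'$. Consider \eqref{eq:product} with $T$-equivariant Gromov--Witten invariants, the equivariant pairing, and the weights $y^{\bar d}$. For fixed $d$ and fixed degree in $t$, only finitely many $k$ contribute. So the formula defines a commutative associative product on the free $K[[t]]$-module
\[
\widehat H_T=H^*_T(Y)\otimes_{\C[t]}K[[t]],
\]
and this product reduces to $\star$ at $t=0$. The dot action extends to $\widehat H_T$, fixing $K$ and permuting the $t_i$.

\begin{theorem}\label{thm:equivariant}
Each primitive idempotent of $(H\otimes K,\star)$ has a unique idempotent lift to $\widehat H_T$. The lifts form a $K[[t]]$-basis that is permuted by the dot action and is isomorphic to $\Sigma_h$ as an $S_n$-set.
\end{theorem}

\begin{proof}
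For $v\in S_n$, the map $F\mapsto vF$ is an isomorphism $\Hess(\sS,h)\to\Hess(v\sS v^{-1},h)$ that twists the $T$-action by $v$. Compose it with parallel transport along a path of regular diagonal matrices from $v\sS v^{-1}$ to $\sS$. Restriction to the fixed points shows that the resulting map on $H^*_T(Y)$ is the dot action of $v$. Both maps preserve equivariant Gromov--Witten invariants, up to the permutation of the $t_i$. Since $v$ fixes $\bar d$ and the lift of $\tau'$, it acts on $\widehat H_T$ by a ring automorphism.

The ring $\widehat H_T$ is commutative and complete for the ideal $(t_1,\dots,t_n)$, so idempotents lift uniquely modulo this ideal. The lifts form a basis by Nakayama's lemma. By uniqueness, $v$ sends the lift of $e$ to the lift of $v\cdot e$.
\end{proof}

In the smallest interesting case, the idempotents are visible already in small quantum cohomology.

\begin{example}
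Let $h=(2,3,3)$. Then $Y$ is the toric del Pezzo surface of degree $6$. By the theorem of Batyrev and Givental \cite{Bat,Giv}, its small quantum cohomology ring at an invariant parameter is the ring of functions on the critical locus of
\[
a(z_1+z_2+z_3)+b(z_1^{-1}+z_2^{-1}+z_3^{-1})\qquad\text{on the torus } z_1z_2z_3=1 .
\]
Here $a,b\ne0$ are parameters, and the dot action permutes the $z_i$. The function $az_i$ is the class $D_i$ of the curve on which $F_1$ is the $i$th eigenline. The $D_i$ are the images in ordinary cohomology of an orbit of the top-coset classes of \cite{HPT}.

A point is critical exactly when $az_i-b/z_i$ does not depend on $i$. For $a^3+b^3\ne0$ there are six critical points. Three of them are the fixed points $(\zeta,\zeta,\zeta)$ with $\zeta^3=1$. The other three are the permutations of $(-a/b,\,-a/b,\,b^2/a^2)$. This agrees with the chromatic symmetric function $3e_3+e_{21}$ of the path on three vertices. The idempotents in the orbit of type $(2,1)$ are
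\[
\Bigl(\frac{ab}{a^3+b^3}\Bigr)^{2}(D_i-D_j)\star(D_i-D_k),\qquad\{i,j,k\}=\{1,2,3\}.
\]
A quotient ring isomorphic to $M^{(2,1)}$, as in Theorem~\ref{thm:classical}(2), is the quotient of $H$ by the ideal generated by $H^2(Y)^{S_3}$.
\end{example}

\begin{problem}
Is the small quantum cohomology ring of $\Hess(\sS,h)$ semisimple at a generic $S_n$-invariant parameter for every $h$? If so, find explicit equations for its spectrum, and formulas for its idempotents in terms of the GKM graph.
\end{problem}

\end{document}
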